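\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\dbar}{\bar\partial}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\h}{\mathbb H}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[Sobolev solutions of the $\dbar$-equation]{Sobolev Solutions of the $\dbar$-Equation on Hartogs Triangles and Lipschitz Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32W05}

\begin{abstract}
The equation $\dbar u=f$ is solved without loss of derivatives in $W^{k,p}$, for all $k\ge1$ and $1<p<\infty$, on every domain $\{|z_1|^\gamma<|z_2|<1\}$. This answers the question of Burchard, Flynn, Lu and Shaw on the $W^1$ cohomology of the Hartogs triangle. The equation is also solved in every $W^s$, $s>0$, on every bounded pseudoconvex Lipschitz domain in $\C^n$. We deduce regularity up to the boundary on Lipschitz domains and closed range on annuli with non-smooth holes.
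\end{abstract}

\maketitle

\section{Introduction}

On a bounded pseudoconvex domain, the equation $\dbar u=f$ can be solved in $L^2$ for every $\dbar$-closed $f\in L^2$ \cite{Hor}. If the boundary is smooth, Kohn's theorem \cite{Kohn} says that it can also be solved in each Sobolev space $W^s$. We remove the smoothness hypothesis in two settings. The first is the family of generalized Hartogs triangles
\begin{equation}
\h_\gamma=\{z\in\C^2:|z_1|^\gamma<|z_2|<1\},\qquad \gamma>0,
\end{equation}
whose boundaries are not graphs near the origin. The second is the class of \emph{Lipschitz domains}, which near each boundary point consist of the points above a Lipschitz graph. We prove two theorems.

\begin{theorem}\label{T:triangle}
Let $\gamma>0$ be real, let $k\ge1$ be an integer, and let $1<p<\infty$. There is a bounded linear operator $T$ from the $\dbar$-closed forms in $W^{k,p}_{0,1}(\h_\gamma)$ to $W^{k,p}(\h_\gamma)$ such that $\dbar Tf=f$.
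\end{theorem}

\begin{theorem}\label{T:lipschitz}
Let $\Omega\subset\C^n$ be a bounded pseudoconvex Lipschitz domain, let $1\le q\le n$, and let $s>0$ be real. There is a bounded linear operator $T$ from the $\dbar$-closed forms in $W^s_{0,q}(\Omega)$ to $W^s_{0,q-1}(\Omega)$ such that $\dbar Tf=f$.
\end{theorem}

The classical triangle $\h_1$ is a standard test case for the $\dbar$-problem. Chaumat and Chollet \cite{CC} solve the equation there in H\"older spaces, although data smooth on $\overline{\h}_1$ need not have a solution smooth on $\overline{\h}_1$. Chakrabarti and Shaw \cite{CS} obtain estimates in weighted Sobolev spaces. The closest result to Theorem \ref{T:triangle} is due to Pan and Zhang \cite{PZ}, who prove the case $\gamma=1$, $p>4$. Burchard, Flynn, Lu and Shaw \cite{BFLS} show that $\h_1$ is a Sobolev extension domain and ask whether $H^{0,1}_{W^1}(\h_1)$ vanishes. The case $\gamma=k=1$, $p=2$ of Theorem \ref{T:triangle} shows that it does.

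On a general pseudoconvex Lipschitz domain, Sobolev estimates for small $s>0$ follow from work of Berndtsson and Charpentier \cite{BC} and Harrington \cite{Har08}. Harrington \cite{Har09} treats $C^k$ boundaries, in a range of $s$ limited by $k$. Solutions smooth up to the boundary are obtained by Dufresnoy \cite{Duf} when the closure has a suitable Stein neighborhood basis, and by Michel and Shaw \cite{MS} for piecewise smooth boundaries. Solvability in $W^1$ on a Lipschitz domain is the condition that governs the $L^2$ theory of an annulus having that domain as its hole \cite{FLS,CLS}. Those papers leave open whether it follows from pseudoconvexity. Theorem \ref{T:lipschitz} shows that it does. We know of no earlier answer to either question.

Our starting point is Edholm's computation of the Bergman kernels of certain $\h_\gamma$ \cite{Edh}. He relates these domains to a product domain by monomial maps, and sums a known kernel over the inverse branches by Bell's rule \cite{Bell}. We transfer solution operators in the same way. Passing to an infinite covering lets us include irrational $\gamma$. The proof of Theorem \ref{T:lipschitz} is logically independent of this construction. It also averages over holomorphic maps, but the maps are translations.

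Several other ingredients are borrowed. Formula \eqref{E:thin} adapts the usual solution formula on a product; see \cite{JY}. Taylor polynomials and Hardy inequalities at the vertex appear in \cite{PZ}. Extending the data across the boundary is a device of Lieb and Range \cite{LR}. The proof of Theorem \ref{T:lipschitz} uses Dufresnoy's shrinking neighborhoods, one-sided mollifiers as in Rychkov \cite{Ry}, and Kohn's weight $e^{-t|z|^2}$. Here the shrinking neighborhoods exist only locally. The new point is that the local solutions are $O(t^{-1/2})$ in a norm for which cutoff functions act with bounds independent of $t$, so they can be patched by a Neumann series.

\section{Preliminaries}

We write $A\lesssim B$ if $A\le CB$ with $C$ independent of the functions involved, and $A\approx B$ if also $B\lesssim A$. The tensor of derivatives of order $j$ is denoted by $\nabla^j$. A \emph{closed} form always means a $\dbar$-closed form, and polynomials may involve conjugate variables.

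\subsection{Sobolev spaces}\label{SS:sobolev}

The space $W^{k,p}(\Omega)$ consists of the functions whose derivatives of order at most $k$ lie in $L^p(\Omega)$. Norms of forms are taken coefficientwise.

For bounded Lipschitz $\Omega$, let $W^s(\Omega)$ be the space of restrictions of the $L^2$ Sobolev space $W^s(\C^n)$. Stein's extension operator \cite{Stein} is bounded on all these spaces for $s\ge0$. Hence $W^k=W^{k,2}$, and for $0<s<N$ the real interpolation space $(L^2(\Omega),W^N(\Omega))_{s/N,2}$ is $W^s(\Omega)$; see \cite{BL}.

We also need Jones's theorem \cite{Jones}. Suppose that any two sufficiently close points $z,z'$ of a domain $\Omega$ are joined in $\Omega$ by an arc of length $\lesssim|z-z'|$ whose points $y$ satisfy
\begin{equation}\label{E:jones}
\operatorname{dist}(y,b\Omega)\gtrsim\min(|y-z|,|y-z'|).
\end{equation}
Then there is a bounded linear extension operator $W^{k,p}(\Omega)\to W^{k,p}(\C^n)$.

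\subsection{Basic estimates for $\dbar$}\label{SS:basic}

Let $U\subset\C^n$ be a bounded pseudoconvex open set, and let $t>0$ and $q\ge1$. By H\"ormander's theorem \cite{Hor}, each closed $g\in L^2_{0,q}(U)$ equals $\dbar u$ for a form $u$, linear in $g$, with
\begin{equation}\label{E:hormander}
\int_U|u|^2e^{-t|z|^2}\le\frac{C_n}{t}\int_U|g|^2e^{-t|z|^2}.
\end{equation}

Let $\vartheta$ be the formal adjoint of $\dbar$, normalized so that $\dbar\vartheta+\vartheta\dbar=-\Delta/4$. Let $\Phi$ be the Newtonian kernel, with $\Delta\Phi=\delta$, and put $\mathcal Ng=-4\vartheta(\Phi*g)$. On compactly supported forms, $\mathcal N$ gains one derivative locally in each $L^p$ Sobolev scale, $1<p<\infty$. If $g$ is closed on $U$ and $\chi\in C_c^\infty(U)$, then
\begin{equation}\label{E:newton}
g-\dbar\mathcal N(\chi g)=(1-\chi)g+\mathcal N(\dbar\chi\wedge g).
\end{equation}
The right side is smooth on any open set where $\chi=1$. Applying \eqref{E:hormander} to it gives the usual interior estimate: a closed $(0,1)$-form in $W^{l,p}$ of a ball has a solution in $W^{l+1,p}$ of any smaller concentric ball, given by a bounded linear operator.

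\subsection{The unit disc}

Let $P$ be the Bergman projection of the unit disc $D$, and let
\[
\mathcal Cg(w)=\frac1\pi\int_D\frac{g(\xi)}{w-\xi}\,dA(\xi),\qquad K=(I-P)\mathcal C.
\]
For $1<p<\infty$ and $j\ge0$, it is classical that $P$ is bounded on $W^{j,p}(D)$ and that $\mathcal C:W^{j,p}(D)\to W^{j+1,p}(D)$ is bounded. On $W^{1,p}(D)$ we have
\begin{equation}\label{E:homotopy}
\partial_{\bar w}K=I,\qquad K\partial_{\bar w}=I-P.
\end{equation}

Fix $k\ge1$. For $0\le a<k$, let $P_ag$ be the term of degree $a$ in the Taylor series of $Pg$, and let $P_k=P-\sum_{a<k}P_a$. Each $P_a$ annihilates polynomials of degree less than $a$ and does not raise degrees. The operator $K$ raises degrees by at most one. Subtracting a polynomial from $g$ and using the Poincar\'e inequality, we obtain the following bounds in $L^p(D)$:
\begin{gather}
\|Kg\|\lesssim\|g\|,\qquad \|\nabla^{j+1}Kg\|\lesssim\|\nabla^jg\|,\label{E:K}\\
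\|\nabla^jP_ag\|\lesssim\min\big(\|\nabla^jg\|,\|\nabla^ag\|\big)\quad (j\le a).\label{E:P}
\end{gather}
Also $\nabla^jP_ag=0$ for $a<j\le k$. The operators $P_a$ commute with rotations, and so does the operator $g\,d\bar w\mapsto Kg$.

\section{Monomial Coverings and Construction of the Solutions}

Fix a real number $m\ge1$ and define
\[
\Theta(w,\zeta)=(we^{m\zeta},e^\zeta).
\]
For integer $m$, this is the map $(w,z_2)\mapsto(wz_2^m,z_2)$ of \cite{Edh} with $z_2=e^\zeta$. For every $m$ it is a covering $\C^2\to\C\times\C^*$, whose deck group is generated by
\[
(w,\zeta)\mapsto(e^{-2\pi im}w,\zeta+2\pi i).
\]
We identify functions of $z$ with \emph{invariant} functions of $(w,\zeta)$. Write $x=\re\zeta$, $r=|z_2|=e^x$ and $Q=2m+2$. The real Jacobian of $\Theta$ is $r^Q$.

Let $M=\{|w|<R,\ x<x_0\}$, with $R$ and $x_0$ finite. Note that $r\approx|z|$ on $\Theta(M)$. For functions on $M$, set
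\begin{align*}
\|g\|_\sigma&=\|e^{-\sigma x}g\|_{L^p(M\cap\{0<\im\zeta<2\pi\})},\\
[g]_{l,\sigma}&=\sum_{a+b\le l}\|\nabla_w^a\nabla_\zeta^bg\|_{\sigma+(m-1)a}.
\end{align*}
Then $\|g\|_{\sigma'}\lesssim\|g\|_\sigma$ for $\sigma'\le\sigma$. If $g$ is invariant, then $\|g\|_\sigma=\|r^{-\sigma-Q/p}g\|_{L^p(\Theta(M))}$.

The first lemma relates these norms to Sobolev norms in $z$. Its proof is deferred to Section \ref{S:norms}. A gradient without a subscript is taken in $z$.

\begin{lemma}\label{L:norms}
\textup{(a)} For invariant $g$,
\[
[g]_{l,\sigma}\approx\sum_{j\le l}\|r^{j-\sigma-Q/p}\nabla^jg\|_{L^p(\Theta(M))}.
\]

\textup{(b)} Let $M=D\times\{x<0\}$, so that $\Theta(M)=\h_{1/m}$. Let $\sigma\le k-Q/p$ with $\sigma\notin\Z$. There is a bounded linear map $\Pi$ from $W^{k,p}(\h_{1/m})$ to the polynomials of degree less than $\sigma$ such that
\[
[g-\Pi g]_{k,\sigma}\lesssim\|g\|_{W^{k,p}}.
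\]
Here $\Pi=0$ if $\sigma<0$. Applied coefficientwise, $\Pi$ takes closed $(0,1)$-forms to closed forms.
\end{lemma}

The second lemma solves $\dbar$ along the monomial curves $w=\text{const}$.

\begin{lemma}\label{L:leaf}
Let $0\le a\le l$ be integers, let $\sigma\in\R$ and $\varepsilon>0$, and put $\beta=\sigma+(m-1)a$. There is a linear operator $\Lambda$ with the following property. Suppose $g$ is invariant, $\nabla_w^jg=0$ for $a<j\le l$, and
\[
A(g):=[g]_{l,\sigma}+\sum_{j\le a}\|\nabla_w^jg\|_\beta<\infty.
\]
Then $\Lambda g$ is invariant, $\partial_{\bar\zeta}\Lambda g=g$, and $[\Lambda g]_{l,\sigma-\varepsilon}\lesssim A(g)$. If $g$ is holomorphic in $w$, or vanishes for $|w|>1$, then the same is true of $\Lambda g$.
\end{lemma}

\begin{proof}
Extend $g$ past $x=x_0$ by a higher order reflection in $x$, cut off so that it vanishes for $x>x_0+1$. This preserves the hypotheses and changes the norms by bounded factors. Choose $\eta\in C_c^\infty((\beta-\varepsilon,\beta))$ with integral one, and set
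\[
E(\tau)=\frac1{\pi\tau}\int e^{\lambda\tau}\eta(\lambda)\,d\lambda .
\]
The integral is entire in $\tau$ and equals $1$ at $\tau=0$, so $\partial_{\bar\tau}E=\delta$. Let $\Lambda g=E*g$, with convolution in $\zeta$ alone. By invariance, this is a sum over the branches of $\Theta^{-1}$:
\begin{equation}\label{E:branches}
\Lambda g(w,\zeta)=\sum_{\nu\in\Z}\int_{0<\im\xi<2\pi}E(\zeta-\xi-2\pi i\nu)\,g(e^{2\pi im\nu}w,\xi)\,dA(\xi).
\end{equation}
The estimates below show that it converges absolutely almost everywhere.

Using a cutoff near $0$, write $E=E_0+E_1$, with $E_0$ integrable and compactly supported, and $E_1$ smooth. The $L^p$ norms in $w$ of $g$ and its derivatives are $2\pi$-periodic in $\im\zeta$. Minkowski's inequality therefore gives
\[
[E_0*g]_{l,\sigma}\lesssim[g]_{l,\sigma}.
\]
Integration by parts in $\lambda$ shows that, for every $b$,
\[
|\nabla^bE_1(\tau)|\lesssim(1+|\tau|)^{-3}\big(e^{\beta\re\tau}+e^{(\beta-\varepsilon)\re\tau}\big).
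\]
Convolution with $(1+|\tau|)^{-3}e^{\lambda\re\tau}$ is bounded for $\|\cdot\|_\lambda$, again by Minkowski's inequality. Use this for $\lambda=\beta$ and $\lambda=\beta-\varepsilon$, together with $\|\cdot\|_{\beta-\varepsilon}\lesssim\|\cdot\|_\beta$. We get
\[
\|\nabla_w^j\nabla_\zeta^b(E_1*g)\|_{\beta-\varepsilon}\lesssim\|\nabla_w^jg\|_\beta\qquad(j\le a).
\]
Since $\beta-\varepsilon\ge\sigma-\varepsilon+(m-1)j$ for $j\le a$, the estimate follows. The identity $\partial_{\bar\tau}E_0+\partial_{\bar\tau}E_1=\delta$ gives the equation. The other assertions hold because $\Lambda$ acts only in $\zeta$ and commutes with imaginary translations.
\end{proof}

\subsection{Proof of Theorem \ref{T:triangle} for $\gamma\le1$}
Here the triangle itself is covered by a product.

\begin{proof}
Let $m=1/\gamma$, $M=D\times\{x<0\}$ and $\kappa=k-Q/p$. Choose a non-integer $\sigma\in(\kappa-1,\kappa)$. Let $f\in W^{k,p}_{0,1}(\h_\gamma)$ be closed.

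By Lemma \ref{L:norms}(b), $\Pi f$ is a closed polynomial form. The Poincar\'e lemma in the variables $\bar z$ gives it a polynomial solution, which depends linearly on $\Pi f$. It remains to solve for $f-\Pi f=f_1\,d\bar z_1+f_2\,d\bar z_2$. The pullback of this form is $F_1\,d\bar w+F_2\,d\bar\zeta$, where
\[
F_1=e^{m\bar\zeta}f_1,\qquad F_2=m\bar z_1f_1+\bar z_2f_2,\qquad \partial_{\bar\zeta}F_1=\partial_{\bar w}F_2.
\]
Both $F_1\,d\bar w$ and $F_2$ are invariant, and Lemma \ref{L:norms} gives
\[
[F_1]_{k,\sigma+m}+[F_2]_{k,\sigma+1}\lesssim\|f\|_{W^{k,p}}.
\]

Let $\Lambda_a$ be the operator of Lemma \ref{L:leaf} with $l=k$, with $\sigma+1$ in place of $\sigma$, and with $\varepsilon=\sigma+1-\kappa>0$. By \eqref{E:P}, the function $P_aF_2$ satisfies its hypotheses, with $A(P_aF_2)\lesssim[F_2]_{k,\sigma+1}$. Define the invariant function
\begin{equation}\label{E:thin}
u=KF_1+\sum_{a=0}^k\Lambda_aP_aF_2,
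\end{equation}
where $K$ and $P_a$ act in $w$. The sum is holomorphic in $w$, so \eqref{E:homotopy} gives
\[
\partial_{\bar w}u=F_1,\qquad \partial_{\bar\zeta}u=K\partial_{\bar w}F_2+PF_2=F_2.
\]

We have $\sigma+1\le\sigma+m$ and $\sigma+1+(m-1)(j+1)=\sigma+m+(m-1)j$. Hence \eqref{E:K} gives $[KF_1]_{k,\sigma+1}\lesssim[F_1]_{k,\sigma+m}$. Together with Lemma \ref{L:leaf}, this yields $[u]_{k,\kappa}\lesssim\|f\|_{W^{k,p}}$. By Lemma \ref{L:norms}(a),
\[
\sum_{j\le k}\|r^{j-k}\nabla^ju\|_{L^p(\h_\gamma)}\lesssim\|f\|_{W^{k,p}}.
\]
Since $r<1$, this bounds $\|u\|_{W^{k,p}}$.
\end{proof}

\subsection{Proof of Theorem \ref{T:triangle} for $\gamma>1$}\label{SS:fat}
Now we apply the covering to the complement of the triangle.

\begin{proof}
Put $m=\gamma$ and interchange the coordinates. The domain becomes $\Omega=\{|z_2|^m<|z_1|<1\}$, and its complement is $X\cup Y$, where
\[
X=\{|z_1|\le|z_2|^m\},\qquad Y=\{|z_1|\ge1\}.
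\]

\textbf{1. Extension of the data.} We check Jones's condition. The argument is valid for all $m\ge1$. Away from the origin $\Omega$ is Lipschitz, so consider $z,z'\in\Omega$ near $0$, and let $d=|z-z'|$. Near $0$ the function $|z_2|^m$ is $1$-Lipschitz, and the distance to $b\Omega$ is at least $\varrho/2$, where $\varrho=|z_1|-|z_2|^m$.

Move both points by increasing the modulus of the first coordinate by $3d$. Along these segments $\varrho$ increases at unit speed. Join the new points by interpolating $|z_1|$, $\arg z_1$ and $z_2$ linearly, using the shorter angle $\theta$. Along this path $\varrho\ge d$. Its length is $\lesssim d$, because $\theta\min(|z_1|,|z_1'|)\le\pi d/2$. This proves \eqref{E:jones}.

A closed $f\in W^{k,p}_{0,1}(\Omega)$ therefore has an extension $\tilde f\in W^{k,p}_{0,1}(\C^2)$ with compact support. Put $l=k-1$ and write $\dbar\tilde f=F\,d\bar z_1\wedge d\bar z_2$. Then $F\in W^{l,p}(\C^2)$ is supported in $X\cup Y$.

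We split $F=F_X+F_Y$, linearly and boundedly in $W^{l,p}$, into pieces with compact support in $X$ and in $Y$. A partition of unity does this away from the torus $|z_1|=|z_2|=1$. Near the torus, use the coordinates
\[
\xi_1=|z_1|-1,\qquad \xi_2=|z_2|^m-|z_1|,\qquad \arg z_1,\qquad \arg z_2.
\]
The localized $F$ vanishes where $\xi_1<0$ and $\xi_2<0$. Let $F_X$ be the extension of its restriction to $\{\xi_1<0\}$ by higher order reflection in $\xi_1$. Then $F_X$ vanishes for $\xi_2<0$, and $F-F_X$ vanishes for $\xi_1<0$, as required.

\textbf{2. A correction supported in $Y$.} Let $B=\{|z|<3\}$. Let $G_Y$ be the convolution of $F_Y$ with $1/(\pi z_2)$ in the variable $z_2$, and put $g_Y=-G_Y\,d\bar z_1$. This form is supported in $Y$, is bounded in $W^{l,p}(B)$ by a multiple of $\|f\|_{W^{k,p}}$, and satisfies $\dbar g_Y=F_Y\,d\bar z_1\wedge d\bar z_2$.

\textbf{3. A correction supported in $X$.} Take $M=\{|w|<2,\ x<\log3\}$. The function $F_X$ vanishes for $|w|>1$. The Poincar\'e inequality in the discs $|z_1|<2r^m$ gives
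\[
\|r^{-m(l-j)}\nabla^jF_X\|_{L^p(\Theta(M))}\lesssim\|F_X\|_{W^{l,p}}\qquad(j\le l).
\]
Put $\sigma=l-Q/p$. By Lemma \ref{L:norms}(a) and the bound $|\nabla_w^jF_X|\lesssim r^{mj}|\nabla^jF_X|$,
\[
[F_X]_{l,\sigma}+\sum_{j\le l}\|\nabla_w^jF_X\|_{\sigma+(m-1)l}\lesssim\|f\|_{W^{k,p}}.
\]
Multiplication by $r^Q$ shifts all weights by $Q$. Apply Lemma \ref{L:leaf} to $r^QF_X$, with $a=l$, weight $\sigma+Q$ and $\varepsilon=1-1/p$, and set $G=r^{-Q}\Lambda(r^QF_X)$. Then $G$ vanishes for $|w|>1$, and
\begin{equation}\label{E:G}
\begin{gathered}
(\partial_{\bar\zeta}+m+1)G=F_X,\\
\sum_{j\le l}\|r^{j-l+\varepsilon}\nabla^jG\|_{L^p(\Theta(M))}\lesssim\|f\|_{W^{k,p}}.
\end{gathered}
\end{equation}
Extend $G$ by zero, and put $g_X=G\,(m\bar z_1\,d\bar z_2-\bar z_2\,d\bar z_1)$. Since $\partial_{\bar\zeta}=m\bar z_1\partial_{\bar z_1}+\bar z_2\partial_{\bar z_2}$, we have
\begin{equation}\label{E:gX}
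\dbar g_X=F_X\,d\bar z_1\wedge d\bar z_2\quad\text{on }B\setminus\{0\}.
\end{equation}

We check that the origin is removable. By \eqref{E:G}, $|z|^{j-l}\nabla^jg_X\in L^p$ for $j\le l$. So the forms obtained by cutting off $g_X$ at $|z|\approx\delta$ are bounded in $W^{l,p}(B)$ as $\delta\to0$. It follows that $\|g_X\|_{W^{l,p}(B)}\lesssim\|f\|_{W^{k,p}}$. Also $r^\varepsilon G\in L^p$, and $r^{-\varepsilon p/(p-1)}=r^{-1}$ is integrable. H\"older's inequality gives $g_X/|z|\in L^1(B)$, so the same cutoffs show that \eqref{E:gX} holds on all of $B$.

\textbf{4. Conclusion.} The form $\tilde f-g_X-g_Y$ is closed on $B$, belongs to $W^{k-1,p}(B)$, and equals $f$ on $\Omega$. The interior estimate of Section \ref{SS:basic} gives it a solution in $W^{k,p}(\{|z|<2\})$, which we restrict to $\Omega$. Every step is linear and bounded.
\end{proof}

\subsection{Proof of Theorem \ref{T:lipschitz}}\label{SS:lip}
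We construct an approximate solution whose error is a contraction in a suitable norm.

\begin{proof}
\textbf{1. The norm.} Fix an integer $N>s$. Let $t$ be large, let $0<h_0\le1/t$, and put $h_j=2^{-j}h_0$. \emph{In this proof the constants in $\lesssim$ are independent of $t$, $h_0$ and $j$.} Set
\[
\|g\|_U^2=\int_U|g|^2e^{-t|z|^2},\qquad \|g\|_{U,h}=\sum_{b\le N}h^b\|\nabla^bg\|_U.
\]
On a fixed bounded set, a translation of size $O(1/t)$ changes the weight by a bounded factor. We use this in each application of Minkowski's inequality below. Define
\[
\tn f=\inf\Big\{\Big(\sum_{j\ge0}2^{2js}\|f_j\|_{\Omega,h_j}^2\Big)^{1/2}:\ f=\sum_{j\ge0}f_j\text{ in }L^2(\Omega)\Big\}.
\]
The pieces $f_j$ need not be closed.

For fixed $t$, the norm $\|g\|_{\Omega,h}$ is comparable to $\|g\|_{L^2}+h^N\|g\|_{W^N}$, uniformly for $h\le1$. Thus $\tn\cdot$ is a $J$-method norm for $(L^2,W^N)_{s/N,2}$; see \cite[Chapter 3]{BL}. It is therefore equivalent to the norm of $W^s(\Omega)$. The constants in this equivalence depend on $t$ and $h_0$, and we use it only after these are fixed.

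\textbf{2. Decomposition into closed forms.} Since $\Omega$ is Lipschitz, each point of $\overline\Omega$ is the center of a ball $B$ for which there is a vector $v$ with
\begin{equation}\label{E:cone}
(\Omega\cap3B)+h\mathcal K\subset\Omega,\qquad \mathcal K=\{\lambda y:0\le\lambda\le3,\ |y-v|\le1\},
\end{equation}
for all small $h>0$. At a boundary point, take for $v$ a long vector in the upward direction of the graph. Put
\[
V=\Omega\cap B,\qquad U_h=2B\cap(\Omega-hv).
\]
The open set $U_h$ is pseudoconvex. For small $h$, it contains the closed ball of radius $h$ about each point of $V$, by \eqref{E:cone}.

Choose $\varphi\in C_c^\infty(\{|y-2v|<1\})$ with integral one and with vanishing moments of orders $1,\dots,N-1$. Set
\[
S_hf(z)=\int f(z+hy)\varphi(y)\,dy.
\]
For $z\in U_h$, the point $z'=z+hv$ lies in $\Omega\cap3B$, and
\begin{align*}
S_hf(z)&=\int f(z'+hy)\varphi(y+v)\,dy,\\
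(S_h-S_{2h})f(z)&=\int f(z'+hy)\psi(y)\,dy,
\end{align*}
where $\psi(y)=\varphi(y+v)-2^{-2n}\varphi((y+v)/2)$. Both kernels are supported in $\mathcal K$. So both forms are defined on $U_h$ by the values of $f$ in $\Omega$, and they are closed there if $f$ is closed.

The kernel $\psi$ annihilates polynomials of degree less than $N$, since each of its two terms evaluates them at $-v$. The derivatives of $\psi$ annihilate them as well. Differentiating the kernels gives
\begin{align}
\|S_hf\|_{U_h,h}+\|(S_h-S_{2h})f\|_{U_h,h}&\lesssim\|f\|_\Omega,\label{E:S1}\\
\|(S_h-S_{2h})f\|_{U_h,h}&\lesssim h^N\|\nabla^Nf\|_\Omega\label{E:S2}
\end{align}
for $h\le1/t$ and arbitrary $f$. For \eqref{E:S2} we used Taylor's formula at $z'$ with integral remainder. The segments involved lie in $\Omega$ by \eqref{E:cone}.

Let $f\in W^s_{0,q}(\Omega)$ be closed. Put $g_0=S_{h_0}f$, and $g_j=(S_{h_j}-S_{2h_j})f$ for $j\ge1$. Then $g_j$ is closed on $U_{h_j}$, and $\sum g_j=f$ in $L^2(V)$. For any decomposition $f=\sum f_l$, use \eqref{E:S1} when $l\ge j$ and \eqref{E:S2} when $l<j$. This gives
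\[
\|g_j\|_{U_{h_j},h_j}\lesssim\sum_{l\ge0}\min(1,2^{-N(j-l)})\|f_l\|_{\Omega,h_l}.
\]
The sequence $2^{ds}\min(1,2^{-Nd})$, $d\in\Z$, is summable because $0<s<N$. By Young's inequality for sequences,
\begin{equation}\label{E:pieces}
\sum_{j\ge0}2^{2js}\|g_j\|_{U_{h_j},h_j}^2\lesssim\tn f^2.
\end{equation}

\textbf{3. Small local solutions.} Let $\rho_h$ be a standard radial mollifier supported in $\{|z|\le h\}$, and let $\Gamma_h=\Phi-\rho_h*\Phi$. By the mean value property, $\Gamma_h$ is supported in the same ball. Moreover $\Delta\Gamma_h=\delta-\rho_h$, and $\|\nabla\Gamma_h\|_{L^1}\lesssim h$ by scaling.

Let $\tilde u_j$ be the solution of $\dbar\tilde u_j=g_j$ on $U_{h_j}$ given by \eqref{E:hormander}. On $V$, define
\[
u_j=\rho_{h_j}*\tilde u_j-4\vartheta(\Gamma_{h_j}*g_j).
\]
As $g_j$ is closed,
\[
\dbar u_j=\rho_{h_j}*g_j+\Delta(\Gamma_{h_j}*g_j)=g_j.
\]
To estimate $\nabla^bu_j$, let the $b$ derivatives fall on $\rho_{h_j}$ in the first term and on $g_j$ in the second. Since $h_j\le1/t$, we obtain
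\begin{equation}\label{E:small}
\|u_j\|_{V,h_j}\lesssim\|\tilde u_j\|_{U_{h_j}}+h_j\|g_j\|_{U_{h_j},h_j}\lesssim t^{-1/2}\|g_j\|_{U_{h_j},h_j}.
\end{equation}
Hence $u=\sum u_j$ converges in $L^2(V)$, is linear in $f$, and satisfies $\dbar u=f$ on $V$.

For fixed $\chi\in C_c^\infty(B)$, the product rule gives $\|\chi u_j\|_{\Omega,h_j}\lesssim\|u_j\|_{V,h_j}$. Use $\chi u=\sum\chi u_j$ as a decomposition in the definition of $\tn\cdot$. By \eqref{E:pieces} and \eqref{E:small},
\begin{equation}\label{E:cutoff}
\tn{\chi u}\lesssim t^{-1/2}\tn f.
\end{equation}

\textbf{4. Patching.} Cover $\overline\Omega$ by finitely many such balls $B_i$. Take $\chi_i\in C_c^\infty(B_i)$ with $\sum\chi_i=1$ near $\overline\Omega$. These choices do not depend on $t$. Let $u^i$ be the local solutions, and set
\[
T_0f=\sum_i\chi_iu^i,\qquad \mathcal Ef=f-\dbar T_0f=-\sum_i\dbar\chi_i\wedge u^i.
\]
The form $\mathcal Ef$ is closed. Apply \eqref{E:cutoff} to the functions $\chi_i$ and to their first derivatives. This gives
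\[
\tn{T_0f}+\tn{\mathcal Ef}\le Ct^{-1/2}\tn f,
\]
with $C$ independent of $t$ and $h_0$. Fix $t$ so large that $Ct^{-1/2}\le1/2$. The closed forms make up a closed subspace of $W^s_{0,q}(\Omega)$, and on this subspace
\[
T=T_0\sum_{\nu\ge0}\mathcal E^\nu
\]
satisfies $\dbar Tf=f$ and $\tn{Tf}\le\tn f$.
\end{proof}

\begin{remark}\label{R:uniform}
The operators $T_0$ and $\mathcal E$ depend on $N$, $t$ and $h_0$, but not on $s$. Thus one operator $T$ can be made to work for any finite set of positive exponents. Once $t$ is fixed, the bound $\tn{Tf}\le\tn f$ holds for every $h_0\le1/t$.
\end{remark}

\section{Consequences of the Sobolev Estimates}

\subsection{Smooth solutions and approximation}

On smoothly bounded domains, part (b) below is Kohn's theorem, and the assertion about the Bergman space is due to Catlin \cite{Cat}. Part (b) fails on $\h_1$ \cite{CC}, so some hypothesis on the boundary is needed.

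\begin{corollary}
Let $\Omega\subset\C^n$ be a bounded pseudoconvex Lipschitz domain.

\textup{(a)} For $s\ge0$ and $q\ge0$, the closed forms in $C^\infty_{0,q}(\overline\Omega)$ are dense among the closed forms in $W^s_{0,q}(\Omega)$. In particular, holomorphic functions smooth on $\overline\Omega$ are dense in the Bergman space.

\textup{(b)} For $q\ge1$, every closed form in $C^\infty_{0,q}(\overline\Omega)$ equals $\dbar u$ for some $u\in C^\infty_{0,q-1}(\overline\Omega)$.
\end{corollary}

\begin{proof}
Let $Z^s$ denote the closed forms of a given degree in $W^s$. We first show that $Z^{s+1}$ is dense in $Z^s$. Let $f\in Z^s$, and let $S^i_h$ be the smoothing operator attached to $B_i$ in Section \ref{SS:lip}. The forms $f_h=\sum\chi_iS_h^if$ are smooth on $\overline\Omega$. As $h\to0$,
\[
f_h\to f,\qquad g_h:=\dbar f_h=\sum_i\dbar\chi_i\wedge(S^i_hf-f)\to0\qquad\text{in }W^s.
\]
It suffices to solve $\dbar u_h=g_h$ with $u_h\in W^{s+1}$ and $u_h\to0$ in $W^s$, since then $f_h-u_h\in Z^{s+1}$ tends to $f$.

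If $s>0$, take $u_h=Tg_h$, with $T$ bounded on both $W^s$ and $W^{s+1}$ as in Remark \ref{R:uniform}. If $s=0$, fix $N$ and $t$ for the exponent $1$. For each $h$, choose $h_0$ so small that $\|g_h\|_{\Omega,h_0}\le2\|g_h\|_\Omega$. The corresponding solution $u_h=Tg_h\in W^1$ satisfies
\[
\|u_h\|_\Omega\lesssim\tn{u_h}\le\tn{g_h}\le2\|g_h\|_\Omega\to0.
\]

To prove (a), start with $f^{(0)}=f$ and choose $f^{(l)}\in Z^{s+l}$ successively, with $\|f^{(l+1)}-f^{(l)}\|_{W^{s+l}}\le2^{-l}\delta$. The limit is closed, is smooth on $\overline\Omega$, and is within $2\delta$ of $f$ in $W^s$.

To prove (b), take solutions $u^{(l)}\in W^l$ from Theorem \ref{T:lipschitz}. Their differences are closed. By density we may alter them successively by closed forms so that $\|u^{(l+1)}-u^{(l)}\|_{W^l}\le2^{-l}$. The limit is a smooth solution.
\end{proof}

\subsection{Closed range on annuli}

The $\dbar$-problem between two smoothly bounded pseudoconvex domains was studied by Shaw \cite{Shaw}. We can now allow the hole to be Lipschitz, or to be the Hartogs triangle. The duality argument follows the approach of \cite{FLS,CLS}.

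\begin{corollary}
Let $\Omega_1\subset\C^n$, $n\ge2$, be a bounded pseudoconvex domain. Let $\Omega_0\Subset\Omega_1$ be a pseudoconvex Lipschitz domain, or let $n=2$ and $\Omega_0=\h_1\Subset\Omega_1$. Put $A=\Omega_1\setminus\overline\Omega_0$. Then the maximal operator $\dbar:L^2_{0,q-1}(A)\to L^2_{0,q}(A)$ has closed range for $1\le q\le n-1$. For $1\le q\le n-2$, its range consists of all closed forms.
\end{corollary}

\begin{proof}
Suppose first that $\Omega_0$ is Lipschitz. Call a form $\alpha$ \emph{admissible} if it has compact support in $\Omega_1$, vanishes on $\Omega_0$, and satisfies $\alpha,\dbar\alpha\in L^2(\C^n)$. Localizing, translating away from $\Omega_0$ and mollifying shows that $\alpha$ is a limit, in the graph norm of $\dbar$, of forms in $C_c^\infty(A)$. So we may integrate by parts against $\alpha$ on $A$.

Let $f\in L^2_{0,q}(A)$ be closed. If $q=n-1$, assume also that $f=\dbar v$ with $v\in L^2(A)$. It suffices to solve $\dbar u=f$ with $\|u\|_{L^2}\lesssim\|f\|_{L^2}$. For $\phi\in W^1_{n,n-q-1}(\Omega_0)$, put
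\[
\ell(\phi)=\int_Af\wedge\dbar\tilde\phi,
\]
where $\tilde\phi$ is a $W^1$ extension with compact support in $\Omega_1$. Two extensions differ by an admissible form. Hence $\ell$ is well defined, and $|\ell(\phi)|\lesssim\|f\|_{L^2}\|\phi\|_{W^1}$.

We claim that $\ell(\phi)=0$ when $\phi$ is closed. If $q\le n-2$, Theorem \ref{T:lipschitz} gives $\phi=\dbar\psi$ with $\psi\in W^1$, and we integrate $f$ by parts against the admissible form $\tilde\phi-\dbar\tilde\psi$. If $q=n-1$, we integrate $v$ by parts against the admissible form $\dbar\tilde\phi$.

For a test form $\phi$ on $\Omega_1$, it follows that
\[
|\ell(\phi)|=|\ell(T\dbar\phi)|\lesssim\|f\|_{L^2}\|\dbar\phi\|_{W^1(\Omega_0)}.
\]
The Hahn--Banach theorem gives $g\in W^{-1}_{0,q}(\C^n)$, supported in $\overline\Omega_0$, with $\|g\|_{W^{-1}}\lesssim\|f\|_{L^2}$ and $\int g\wedge\dbar\phi=\ell(\phi)$. Extend $f$ by zero. Then $F=f-g$ is closed on $\Omega_1$.

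Take $\chi\in C_c^\infty(\Omega_1)$ equal to $1$ near $\overline\Omega_0$. By \eqref{E:newton}, both $\mathcal N(\chi F)$ and $F-\dbar\mathcal N(\chi F)$ have $L^2(\Omega_1)$ norm $\lesssim\|f\|_{L^2}$. Solve for the latter form by \eqref{E:hormander}, add $\mathcal N(\chi F)$, and restrict to $A$. This gives $u$.

Now let $\Omega_0=\h_1$. We use Theorem \ref{T:triangle} and the extension operator of Section \ref{SS:fat}. Only the two integrations by parts need attention, and only at the origin. Let $\chi_\delta$ be a cutoff that vanishes on $\{|z|<\delta\}$ and equals $1$ on $\{|z|>2\delta\}$, with gradient $O(1/\delta)$. For $\alpha\in W^1(\C^2)$, Hardy's inequality gives $\chi_\delta\alpha\to\alpha$ in $W^1$. Hence $\ell$ is well defined.

It remains to show that $\ell$ vanishes on holomorphic forms. By Fej\'er summation, we may assume that the coefficient of $\phi$ is a monomial $z_1^az_2^b\in W^1(\h_1)$. Then $a\ge0$ and $a+b\ge0$. Cutting off in $z_1/z_2$ gives an extension with $|\nabla\tilde\phi|\lesssim1/|z|$. Therefore
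\[
\Big|\int_A\dbar v\wedge\chi_\delta\dbar\tilde\phi\Big|\lesssim\delta^{-2}\int_{A\cap\{|z|<2\delta\}}|v|\lesssim\|v\|_{L^2(A\cap\{|z|<2\delta\})}\to0,
\]
and so $\ell(\phi)=0$.
\end{proof}

\section{Proof of Lemma \ref{L:norms}}\label{S:norms}

We begin with a Hardy inequality.

\begin{lemma}\label{L:hardy}
Let $M=D\times\{x<0\}$ and $\lambda\ne0$. If $g\in L^p(\h_{1/m})$ and $\|\nabla g\|_{\lambda-1}<\infty$, then there is a constant $c$, linear in $g$ and equal to zero if $\lambda<0$, such that
\[
|c|+\|g-c\|_\lambda\lesssim\|\nabla g\|_{\lambda-1}+\|g\|_{L^p(\h_{1/m})}.
\]
\end{lemma}

\begin{proof}
Let $\mu(x)$ be the mean of $g$ over $\{w\in D,\ 0<\im\zeta<2\pi\}$ for fixed $x$. Since $m\ge1$, we have $|\nabla_{w,\zeta}g|\lesssim r|\nabla g|$. The Poincar\'e inequality on this cross-section gives
\[
\|g-\mu\|_\lambda+\|\mu'\|_\lambda\lesssim\|\nabla g\|_{\lambda-1}.
\]
The Sobolev inequality on $(-1,0)$ gives $|\mu(0)|\lesssim\|\mu'\|_\lambda+\|g\|_{L^p(\h_{1/m})}$.

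If $\lambda>0$, then $\mu'$ is integrable by H\"older's inequality. We take $c=\mu(-\infty)$, so that $\mu(x)-c=\int_{-\infty}^x\mu'$. If $\lambda<0$, then constants have finite norm, and we write $\mu(x)=\mu(0)-\int_x^0\mu'$. In either case, the integral multiplied by $e^{-\lambda x}$ is bounded by the convolution of $e^{-\lambda x}|\mu'|$ with the integrable function $e^{-|\lambda x|}$. Young's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:norms}]
(a) Put $\omega=z_1/z_2$, which is bounded on $\Theta(M)$. Consider the vector fields
\begin{gather*}
L_1=z_2\partial_{z_1}=e^{-(m-1)\zeta}\partial_w,\qquad L_2=z_2\partial_{z_2},\\
Z=\partial_\zeta=L_2+m\omega L_1.
\end{gather*}
Since $L_1\omega=1$ and $L_2\omega=-\omega$, these fields and their conjugates preserve the polynomials in $\omega,\bar\omega$.

Form the sum of $|\mathcal Dg|$ over all products $\mathcal D$ of at most $l$ fields from the family $\{L_1,L_2,\bar L_1,\bar L_2\}$. Form the same sum for the family $\{L_1,Z,\bar L_1,\bar Z\}$. By the preceding paragraph, the two sums are pointwise comparable. The first is comparable to $\sum_{j\le l}r^j|\nabla^jg|$. Since $[Z,L_1]=-(m-1)L_1$, the second is comparable to
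\[
\sum_{a+b\le l}e^{-(m-1)ax}|\nabla_w^a\nabla_\zeta^bg|.
\]
Taking the norm $\|\cdot\|_\sigma$ proves (a).

(b) As $\sigma\le k-Q/p$, we have $\|\nabla^kg\|_{\sigma-k}\lesssim\|g\|_{W^{k,p}}$. We proceed downward through $j=k-1,\dots,0$. Suppose that, after subtracting a polynomial from $g$, we have bounded $\|\nabla^ig\|_{\sigma-i}$ for $j<i\le k$. Apply Lemma \ref{L:hardy} with $\lambda=\sigma-j\ne0$ to each derivative of order $j$. Subtract the homogeneous polynomial of degree $j$ whose derivatives of order $j$ are the resulting constants. This polynomial is zero if $j>\sigma$. The subtraction bounds $\|\nabla^jg\|_{\sigma-j}$ and leaves the higher derivatives unchanged.

Let $\Pi g$ be the sum of the polynomials subtracted. Its coefficients are linear in $g$ and are $\lesssim\|g\|_{W^{k,p}}$, and
\begin{equation}\label{E:taylor}
\sum_{j\le k}\|\nabla^j(g-\Pi g)\|_{\sigma-j}\lesssim\|g\|_{W^{k,p}}.
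\end{equation}
By (a), this is the required estimate.

Finally, let $f$ be closed, so that $\dbar\Pi f=-\dbar(f-\Pi f)$. Suppose the coefficient of $\dbar\Pi f$ is a nonzero polynomial of degree $j$. Then $j+1<\sigma<k$, and some derivative of order $j$ of this polynomial is a nonzero constant. By \eqref{E:taylor}, that constant has finite norm $\|\cdot\|_{\sigma-j-1}$. This is impossible, because $\sigma-j-1>0$. Hence $\Pi f$ is closed.
\end{proof}

\end{document}
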